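\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Sing}{\operatorname{Sing}}

\begin{document}

\title{Systems of $R$ cubic forms in $17R$ variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We establish the Hardy--Littlewood formula, the Hasse principle and weak approximation for every non-singular system of $R\geq 2$ rational cubic forms in at least $17R$ variables.
\end{abstract}

\maketitle

\section{Introduction}

By a theorem of Birch \cite{B} from 1962, a non-singular system of $R$ cubic forms in $n\geq 8R^2+9R$ variables has the expected number of integer zeros, and so satisfies the Hasse principle. For one form much more is known, and Hooley \cite{Ho1} obtained the Hasse principle for $n\geq 9$. For systems, Rydin Myerson \cite{RM1}, \cite{RM2} replaced Birch's quadratic condition by the linear one $n\geq 25R$. For $R=2$ both conditions read $n\geq 50$, and in this case Northey and Vishe \cite{NV} proved the Hasse principle for $n\geq 39$. We shall show that $17R$ variables are enough.

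Let $f=(f_1,\dots,f_R)$ be cubic polynomials in $\Z[x_1,\dots,x_n]$, with cubic parts $F=(F_1,\dots,F_R)$. Let $\sigma$ be the dimension of the cone
$$
\{x\in\mathbb{C}^n: F(x)=0,\ \operatorname{rank}(\nabla F_1(x),\dots,\nabla F_R(x))<R\}.
$$
The system $F$ is non-singular when $\sigma=0$. For a smooth compactly supported function $w:\R^n\to\R$ put
$$
N(P)=\sum_{\substack{x\in\Z^n\\ f(x)=0}}w(x/P).
$$

\begin{theorem}\label{thm1}
Suppose that $R\geq 2$ and $n-\sigma\geq 17R$. Then there is a $\delta>0$ such that
$$
N(P)=\mathfrak{S}\,\mathfrak{J}(w)\,P^{n-3R}+O\left(P^{n-3R-\delta}\right).
$$
The singular series $\mathfrak S$ and the singular integral $\mathfrak J(w)$ converge absolutely, and the implied constant depends on $f$ and $w$.
\end{theorem}

With $e(t)=e^{2\pi i t}$ and $e_r(t)=e(t/r)$, the two factors are
$$
\mathfrak S=\sum_{r=1}^\infty\sum_{\substack{a\in(\Z/r\Z)^R\\ (a,r)=1}}S_r(a),\qquad \mathfrak J(w)=\int_{\R^R}I(\gamma)\,\mathrm d\gamma,
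$$
where
$$
S_r(a)=r^{-n}\sum_{x\bmod r}e_r(a\cdot f(x)),\qquad I(\gamma)=\int_{\R^n}w(y)e(\gamma\cdot F(y))\,\mathrm dy.
$$
For two non-singular cubics the number of variables thus drops from $39$ to $34$, and for three it drops from $75$ to $51$.

To describe the proof, write
$$
N(P)=\int_{\T}S(\alpha)\,\mathrm d\alpha,\qquad S(\alpha)=\sum_{x\in\Z^n}w(x/P)e(\alpha\cdot f(x)),\qquad \T=(\R/\Z)^R.
$$
The repulsion principle of \cite{RM1}, \cite{RM2} bounds $S(\alpha)S(\beta)$ in terms of $\alpha-\beta$. It saves about $P^{n/8}$ at a typical $\alpha$, so that integrating $|S(\alpha)|$ requires roughly $n>24R$. We shall not improve this pointwise saving. Instead we show that the values of $S$ on a coset of $(pq_1q_2)^{-1}\Z^R$ add up with square-root cancellation, once a few points have been removed. Here $p\asymp P$ is a prime, and $q_1,q_2$ are primes a little smaller than $P^{1/2}$. Summing over the coset imposes the congruence $f(x)\equiv 0\bmod pq_1q_2$. Differencing along multiples of $q_1$ and then of $q_2$ disposes of two of the primes and makes the phase $\alpha\cdot f$ linear, whatever $\alpha$ may be. What is left is a complete sum modulo $p$. A positivity argument (Lemma~\ref{diag}) eliminates the diagonal terms of this sum, in which there is no cancellation. The removed points are handled by a version of repulsion for differences with prime denominators (Lemma~\ref{level}).

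Several ingredients come from earlier work. Lowering a conductor by means of a congruence which the equation already implies is a device of Browning and Munshi \cite{BM} and Munshi \cite{Mu}. The $q$-analogue of van der Corput's method was used for upper bounds on hypersurfaces by Heath-Brown \cite{HB1}, and on complete intersections by Marmon \cite{Ma}. We also take from them the practice of bounding singular loci by intersecting with a diagonal. The gain from $q_1$ is analogous to that in Heath-Brown's averaged van der Corput method \cite{HB2}, which is used in \cite{NV}. The positivity argument is in the spirit of Lovett's inequality for the bias of tensors \cite{L}.

In Section~\ref{last} we deduce the following.

\begin{theorem}\label{thm2}
Let $F$ be a non-singular system of $R\geq 2$ integral cubic forms in $n\geq 17R$ variables. Then the variety $V\subset\mathbb P^{n-1}$ given by $F=0$ satisfies the Hasse principle and weak approximation. If $V$ has points over every completion of $\mathbb Q$, then for some $c>0$ we have
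$$
\#\{x\in\Z^n\cap[-P,P]^n:F(x)=0\}\sim cP^{n-3R}.
$$
\end{theorem}

Among related recent results, Kim and Yeon \cite{KY} have treated non-singular systems of $R$ quadratic forms in $4R+1$ variables. Dietmann and Wooley \cite{DW} have shown that any $R$ rational cubic forms in more than $30R^2$ variables have a non-trivial rational zero.

\section{Congruences and Poisson summation}

Throughout, $P$ is large, $|\cdot|$ is the maximum norm, and implied constants may depend on $f$ and $w$. We put
$$
n_0=n-\sigma\geq 17R,\qquad m=n_0-R+1\geq 16R+1.
$$
We write $\Delta_zf(x)=f(x+z)-f(x)$ and $\partial_z=z\cdot\nabla$. For a prime $\ell$ and a list $G=(G_1,\dots,G_t)$ of polynomials, $\nu_\ell(G)$ denotes the function of $x$ which equals $\ell^t$ if $G(x)\equiv 0\bmod\ell$ and vanishes otherwise. For the empty list it equals $1$.

Fix $c_0\geq1$ such that $w$ is supported in $|y|\leq c_0/2$. For $1\leq q\leq 2P$ we use the averaging operator
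$$
\E_h^q=(q/P)^n\sum_{h\in q\Z^n,\ |h|\leq c_0P},
$$
which has total mass $\asymp1$. If $\kappa$ is a function on $(\Z/r\Z)^n$, let $\|\kappa\|_2^2$ be the mean of $|\kappa|^2$, and set
$$
\hat\kappa(k)=r^{-n}\sum_{x\bmod r}\kappa(x)e_r(-k\cdot x),\qquad
\|\kappa\|_*=\sup_{\xi\in\R^n}\sum_{k\in\Z^n}\frac{|\hat\kappa(k)|}{(1+P|k/r-\xi|)^{n+1}}.
$$
Note that
\begin{equation}\label{star}
\|\kappa\|_*\ll\max_k|\hat\kappa(k)|\qquad\text{if } r\leq 2P.
\end{equation}

\begin{lemma}\label{poisson}
Let $K$ be a function modulo $r$, let $g$ be a function modulo $q\leq 2P$, and let $\phi$ be a real polynomial.

\textup{(i)} If $\deg\phi\leq 1$ and $W$ is a product of four translates of $w$, then
$$
P^{-n}\sum_xW(x/P)K(x)e(\phi(x))\ll\|K\|_*.
$$

\textup{(ii)} If $\deg\phi\leq 2$ and $W$ is a product of two translates of $w$, then
$$
\Bigl|P^{-n}\sum_xW(x/P)g(x)K(x)e(\phi(x))\Bigr|^2\ll\|g\|_2^2\;\E_h^q\,\|K(\cdot+h)\overline K\|_*.
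$$
\end{lemma}

\begin{proof}
For (i), expand $K$ in additive characters, apply Poisson summation, and use $\hat W(\xi)\ll(1+|\xi|)^{-n-1}$. For (ii), sort $x$ into classes modulo $q$ and apply Cauchy's inequality to the sum over the classes. The left side is then at most
$$
\|g\|_2^2\;\E_h^q\,P^{-n}\sum_xW\Bigl(\frac{x+h}P\Bigr)W\Bigl(\frac xP\Bigr)K(x+h)\overline{K(x)}\,e(\Delta_h\phi(x)),
$$
and (i) applies to the inner sum.
\end{proof}

Now let
$$
\eta=\frac{n_0-1}{2(n_0-2R)},\qquad Z=P^\eta,\qquad \Theta=P^{-(n_0-1)/4}.
$$
Since $\eta$ decreases as $n_0$ grows, we have $1/2<\eta\leq(17R-1)/(30R)$. Choose a prime $p\in[P,2P]$ and distinct primes $q_1,q_2\in[P/Z,2P/Z]$. Then
\begin{equation}\label{sizes}
q_1,q_2\ll p^{1/2}\ll Z\ll p,\qquad Z^{2R-n_0}=\Theta^2.
\end{equation}
The cone $F=0$ has dimension $n-R$, and the same is true modulo any large prime $\ell$. Hence $f$ has $O(\ell^{n-R})$ zeros modulo $\ell$, that is,
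\begin{equation}\label{nu}
\|\nu_\ell(f)\|_2^2\ll\ell^R.
\end{equation}

For $\alpha\in\T$ define a function $v(\alpha)$ on $(\Z/q_1\Z)^n$ by
$$
v(\alpha)(u)=(q_1/P)^n\sum_{x\equiv u\bmod q_1}w(x/P)e(\alpha\cdot f(x)).
$$
Put $M(\alpha)=\|v(\alpha)\|_2^2$. This is unchanged when $\alpha$ is translated by an element of $q_1^{-1}\Z^R$. With $W_z(y)=w(y+z/P)w(y)$, the inner product belonging to $\|\cdot\|_2$ satisfies
\begin{equation}\label{inner}
\langle v(\alpha),v(\beta)\rangle=\E_z^{q_1}\,P^{-n}\sum_xW_z(x/P)\,e(\alpha\cdot f(x+z)-\beta\cdot f(x)).
\end{equation}

\begin{lemma}\label{lower}
Let $\mathcal E\subset\T$ be measurable and invariant under translation by $q_1^{-1}\Z^R$. Then
$$
\int_{\T\setminus\mathcal E}S(\alpha)\,\mathrm d\alpha\ll \frac{P^n}{q_1^{R/2}(pq_2)^R}\;\sup_\alpha\Bigl\|\sum_{\substack{a\bmod p,\ b\bmod q_2\\ \alpha+a/p+b/q_2\notin\mathcal E}}v\Bigl(\alpha+\frac ap+\frac b{q_2}\Bigr)\Bigr\|_2,
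$$
where $a$ and $b$ are vectors with $R$ entries.
\end{lemma}

\begin{proof}
Multiply $S$ by the indicator function of $\T\setminus\mathcal E$, and average over the $(pq_1q_2)^R$ translations by $a/p+b/q_2+c/q_1$. This does not change the integral. For any $\beta$ we have
$$
\sum_{c\bmod q_1}S(\beta+c/q_1)=P^n\langle v(\beta),\nu_{q_1}(f)\rangle.
$$
The lemma now follows from Cauchy's inequality and \eqref{nu}.
\end{proof}

\section{The character sum}

Let $g=(g_1,\dots,g_t)$ be a list of forms in $n$ variables over an algebraically closed field. Each $g_i$ has a prescribed degree $d_i\in\{1,2,3\}$ and is allowed to vanish identically. We assume that some $d_i$ exceeds $1$. Put
$$
\Sing g=\{x:g(x)=0,\ \operatorname{rank}(\nabla g_1(x),\dots,\nabla g_t(x))<t\},\qquad s(g)=\dim\Sing g.
$$
This is a cone containing the origin, and $s(F)=\sigma$. By the Jacobian criterion,
\begin{equation}\label{dim}
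\dim\{g=0\}\leq\max(n-t,s(g)).
\end{equation}
If $g'$ is a sublist of the same kind with $t'$ members, then the points of $\Sing g'$ at which the other $t-t'$ forms vanish belong to $\Sing g$. Therefore
\begin{equation}\label{sub}
s(g')+t'\leq s(g)+t.
\end{equation}
We shall need the following well known case of Zak's theorem on tangencies.

\begin{lemma}\label{zak}
Suppose that all $d_i\geq2$, and let $\xi\neq0$. Let $C_\xi$ be the set of zeros $x\notin\Sing g$ of $g$ for which $\xi$ lies in the span of the $\nabla g_i(x)$. Then $\dim C_\xi\leq s(g)+1$.
\end{lemma}

\begin{proof}
The set $C_\xi\cup\Sing g$ is a closed cone. Suppose that $\dim C_\xi\geq s(g)+2$. After cutting with $s(g)$ general hyperplanes, we find a complete irreducible curve $\Gamma\subset\mathbb P^{n-1}$ which misses $\Sing g$ and lies in the image of $C_\xi$. Over $\Gamma$ we have $\xi=\sum b_i(x)\nabla g_i(x)$, where $b_i$ is a regular section of $\mathcal O_\Gamma(1-d_i)$. These bundles have negative degree, so every $b_i$ vanishes. This contradicts $\xi\neq0$.
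\end{proof}

We use two consequences of Deligne's work. Let $Y\subset\mathbb P^n$ be a complete intersection over $\mathbb F_p$ of dimension $D\geq2$, and let $s\geq0$. Suppose that its section $Y_\infty$ by the hyperplane at infinity has dimension $D-1$, with singular locus of dimension at most $s-1$. Put $Y^\circ=Y\setminus Y_\infty$. By the theorem of Hooley and Katz \cite{Ho2}, in the affine form given in Section~3 of \cite{Ma},
\begin{equation}\label{hooley}
\#Y^\circ(\mathbb F_p)=p^D+O(p^{(D+1+s)/2}).
\end{equation}
Suppose also that $Y_\infty\cap\{k\cdot x=0\}$ has dimension $D-2$, with singular locus of dimension at most $s$. Then Theorem~4 of Katz \cite{K} gives
\begin{equation}\label{katz}
\sum_{x\in Y^\circ(\mathbb F_p)}e_p(k\cdot x)\ll p^{(D+1+s)/2}.
\end{equation}
In both estimates the constants depend only on $n$ and the degrees of the equations.

\begin{lemma}\label{char}
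Let $G=(G_1,\dots,G_t)$ be polynomials over $\mathbb F_p$ with $\deg G_i\leq d_i$ and $t\leq n$. Let $g_i$ be the part of $G_i$ of degree $d_i$, and let $G^\flat$ consist of those $G_i$ with $d_i=1$. Then every Fourier coefficient of $\nu_p(G)-\nu_p(G^\flat)$ is $O(B(s(g)+t))$, where
$$
B(j)=p^{(j+1-n)/2}+p^{j-n}.
$$
\end{lemma}

\begin{proof}
Write $s=s(g)$. Let $G^\flat$ have $u$ members, whose linear parts have rank $\rho$. If $\rho<u$ then every zero of $g$ lies in $\Sing g$, and so $s\geq n-t+u-\rho$.

Suppose first that $s\geq n-t-1$, so that $B(s+t)\geq1$. The mean of $\nu_p(G^\flat)$ is at most $p^{u-\rho}\leq\max(1,p^{s+t-n})$. Since $\dim\{G=0\}\leq\dim\{g=0\}$, it follows from \eqref{dim} that the mean of $\nu_p(G)$ is $O(\max(1,p^{s+t-n}))$. This suffices.

Now let $s\leq n-t-2$. Then $\rho=u$, and we restrict everything to the affine space $G^\flat=0$. This replaces $(n,t)$ by $(n-u,t-u)$ and leaves $s$ unchanged, so we may assume that all $d_i\geq2$. Let $Y$ be defined by the homogenisations of the $G_i$. By \eqref{dim} it is a complete intersection of dimension $D=n-t$, and $Y_\infty$ has dimension $D-1$ with singular locus of dimension $s-1$. Thus \eqref{hooley} deals with the frequency $k=0$. For $k\neq0$, Lemma~\ref{zak} shows that $k,\nabla g_1,\dots,\nabla g_t$ are independent on $Y_\infty$ outside a set of dimension at most $s\leq D-2$. So \eqref{katz} applies. In either case the coefficient is $O(p^{t-n}p^{(D+1+s)/2})$, as required.
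\end{proof}

It remains to see how often $s(g)$ is large for the lists produced by differencing.

\begin{lemma}\label{polar}
Over $\mathbb C$, if all $d_i\geq2$, then
$$
\dim\{(x,h):x\in\Sing(g,\partial_hg)\}\leq n+s(g).
$$
\end{lemma}

\begin{proof}
The pairs with $x\in\Sing g$ are acceptable. The other zeros of $g$ form a smooth variety $U$ of dimension $n-t$, which we may suppose non-empty. Consider the map
$$
\Psi:U\times(\mathbb C^t\setminus\{0\})\to\mathbb C^n\setminus\{0\},\qquad \Psi(x,b)=\sum_ib_i\nabla g_i(x).
$$
Its fibres have dimension at most $s(g)+1$, by Lemma~\ref{zak}. The set on which $\mathrm d\Psi$ has rank $\rho$ has image of dimension at most $\rho$ (Proposition~III.10.6 of \cite{Ha}). So this set has dimension at most $\rho+s(g)+1$, and at its points the kernel of $\mathrm d\Psi$ has dimension $n-\rho$. Hence the set of $(x,b,h,a)$ with $x\in U$, $b\neq0$ and
$$
\partial_hg(x)=0,\qquad \sum_ia_i\nabla g_i(x)+\sum_ib_i\nabla\partial_hg_i(x)=0
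$$
has dimension at most $n+s(g)+1$. Every pair $(x,h)$ with $x\in U\cap\Sing(g,\partial_hg)$ is the projection of a point of this set. The fibres of the projection have positive dimension, since $(a,b)$ may be rescaled. The lemma follows.
\end{proof}

For a large prime $\ell$, and working over $\overline{\mathbb F}_\ell$, put
\begin{gather*}
s_1(z)=s(F,\partial_zF),\qquad s_2(z,h)=s(\partial_zF,\partial_h\partial_zF),\\
s_3(z,h)=s(F,\partial_zF,\partial_hF,\partial_h\partial_zF).
\end{gather*}
For $a\not\equiv0\bmod\ell$ let $c_a(h)$ be the corank modulo $\ell$ of the Hessian matrix of $a\cdot F$ at $h$.

\begin{lemma}\label{strata}
Let $q,q'\leq 2P$ be prime to $\ell$, and let $1\leq H\ll\min(\ell,P/q,P/q')$. With respect to the average $\E_z^q\E_h^{q'}$, and uniformly in $\ell$ and $a$, each of the conditions $s_i\geq j$ has mass $O(\min(1,H^{\sigma-j}))$, and the condition $c_a(h)\geq j$ has mass $O(\min(1,H^{\sigma+R-1-j}))$.
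\end{lemma}

\begin{proof}
We first work over $\mathbb C$. Let $g_z$ be either $(F,\partial_zF)$ or $\partial_zF$. In both cases the cone $\{(x,z):x\in\Sing g_z\}$ has dimension at most $n+\sigma$. In the first case this is Lemma~\ref{polar}. In the second it holds because, by Euler's identity, the cone meets the diagonal $x=z$ in a copy of $\Sing F$. So the $z$ with $s(g_z)=j$ form a set of dimension at most $n+\sigma-j$. Applying Lemma~\ref{polar} to each $g_z$, we find that
$$
\dim\{(x,z,h):x\in\Sing(g_z,\partial_hg_z)\}\leq2n+\sigma.
$$
Hence each locus $s_i\geq j$ has codimension at least $j-\sigma$. By semicontinuity of fibre dimension for cones, these loci are cut out in all characteristics by fixed polynomials over $\Z$. The same bound therefore holds modulo every large $\ell$.

Modulo a large $\ell$ we also have $s(F)=\sigma$. The form $a\cdot F$ vanishes on the cone $\nabla(a\cdot F)=0$. Cutting this cone by $R-1$ suitable forms $F_i$ leaves a subset of $\Sing F$, so its dimension is at most $\sigma+R-1$. Now consider the pairs $(h,y)$ such that $y$ is in the kernel of the Hessian at $h$. They form a cone which meets the diagonal in the cone just considered, and so has dimension at most $n+\sigma+R-1$. Thus the locus $c_a\geq j$ has codimension at least $j-\sigma-R+1$.

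All these loci, and their dilates, are defined by $O(1)$ equations of bounded degree. If such a locus has codimension $d$, then it contains the reductions of a proportion $O(H^{-d})$ of the integer points in any box with sides $\gg H$ (see Section~3 of \cite{Ma}). This gives the lemma.
\end{proof}

In particular we may take $\ell=p$, $H=Z$ and $q,q'\in\{1,q_1,q_2\}$. By \eqref{sizes}, the averages of $B(s_1+2R)$ and of $B(s_2+2R)$ are then
\begin{equation}\label{avg}
\ll\max_{0\leq j\leq n}\min(1,Z^{\sigma-j})B(j+2R)\ll p^{R+(1-n_0)/2}+Z^{-n_0}p^{2R}\ll p^R\Theta^2.
\end{equation}

\section{Large values}

Let $\mathfrak M(Q)$ be the set of $a/r+\theta\in\T$ with $1\leq r\leq Q$, $(a,r)=1$ and $|\theta|\leq QP^{-3}$. We put $\varpi_0=1/(4R+8)$ and $\mathfrak M=\mathfrak M(P^{\varpi_0})$. Away from these major arcs, small sets can be discarded.

\begin{proposition}\label{small}
Fix $0<\varpi\leq\varpi_0$. There is a $\delta>0$ such that, for every $\mathcal E\subset\T$ of measure $O(P^{-R})$,
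$$
\int_{\mathcal E\setminus\mathfrak M(P^\varpi)}|S(\alpha)|\,\mathrm d\alpha\ll P^{n-3R-\delta}.
$$
\end{proposition}

The proof rests on two lemmas, in both of which $1\leq L\leq P^{1/2}$.

\begin{lemma}\label{pair}
Let $\ell,\ell',\ell''\in[P/L,2P/L]$ be distinct primes. Suppose that $\alpha-\beta=a/\ell+a'/\ell'+a''/\ell''$ with $a\not\equiv0\bmod\ell$ and $a'\not\equiv0\bmod\ell'$. Then
$$
S(\alpha)S(\beta)\ll P^{2n}L^{-m/2}.
$$
\end{lemma}

\begin{proof}
We have
$$
S(\alpha)\overline{S(\beta)}=\sum_{|z|\leq c_0P}\sum_xW_z(x/P)\,e((\alpha-\beta)\cdot f(x))\,e(\alpha\cdot\Delta_zf(x)).
$$
Apply Lemma~\ref{poisson}(ii) to the inner sum, with $q=\ell''$, $r=\ell\ell'$, $g=e_{\ell''}(a''\cdot f)$ and $K=e_\ell(a\cdot f)e_{\ell'}(a'\cdot f)$. It is then enough to show that $\E_h^{\ell''}\|\kappa_h\|_*\ll L^{-m}$, where
$$
\kappa_h=e_\ell(a\cdot\Delta_hf)\,e_{\ell'}(a'\cdot\Delta_hf).
$$
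The Fourier coefficients of the first factor are Gauss sums. They have modulus $\ell^{(c_a(h)-n)/2}$ on an affine subspace of $\mathbb F_\ell^n$ of codimension $c_a(h)$, and vanish elsewhere. The same holds for the second factor modulo $\ell'$.

Let $j$ be the larger of the two coranks. By the Chinese remainder theorem, $\hat\kappa_h(k)\ll(P/L)^{j-n}$. Since $1\leq r/P\asymp P/L^2\ll P/L$, any cube of side $r/P$ contains $O((P/L^2)^{n-j})$ points $k$ with $\hat\kappa_h(k)\neq0$. Hence $\|\kappa_h\|_*\ll L^{j-n}$. By Lemma~\ref{strata} with $H=L$, the average of this is $O(L^{\sigma+R-1-n})=O(L^{-m})$.
\end{proof}

\begin{lemma}\label{level}
For a sufficiently large constant $C$, the set
$$
E=\{\alpha\in\T:|S(\alpha)|>CP^nL^{-m/4}\}
$$
has measure at most $4(L/P)^{3R}$.
\end{lemma}

\begin{proof}
Choose distinct primes $\ell_1,\dots,\ell_4\in[P/L,2P/L]$. By Lemma~\ref{pair}, the difference of two points of $E$ cannot have as its exact denominator a product of two or three of them. Say that $\alpha\in E$ is linked at $i$ if $\alpha+a/\ell_i\in E$ for some $a\not\equiv0\bmod\ell_i$. No point is linked at two different indices $i$ and $j$, as its two partners would differ by a vector with exact denominator $\ell_i\ell_j$.

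Thus $E=E_1\cup\dots\cup E_4$, where $E_i$ consists of the points of $E$ which are linked at no index other than $i$. Put $r_i=\prod_{j\neq i}\ell_j$. Two distinct points of $E_i$ cannot differ by an element of $r_i^{-1}\Z^R$. Indeed a prime denominator is excluded by the definition of $E_i$, and a composite one by Lemma~\ref{pair}. So $E_i$ has $r_i^R\geq(P/L)^{3R}$ disjoint translates.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{small}]
The $F_i$ are linearly independent, since $\sigma<n-R$. So there are $y_1,\dots,y_R\in\Z^n$ with $\det(F_j(y_i))\neq0$. Let $\tau=\varpi/(R+1)$ and $\alpha\notin\mathfrak M(P^\varpi)$. By Dirichlet's theorem there are reduced fractions $b_i/r_i$ with
$$
r_i\leq P^{3-\tau},\qquad |r_i\,\alpha\cdot F(y_i)-b_i|\leq P^{\tau-3}.
$$
If all $r_i\leq P^\tau$, then $\alpha$ is within $O(P^{\tau-3})$ of a rational vector with denominator $O(P^{R\tau})$, which is impossible. So some $r_i$ exceeds $P^\tau$. We split $S(\alpha)$ into sums over progressions $x+ty_i$, on which the phase is a cubic in $t$ with leading coefficient $\alpha\cdot F(y_i)$. Partial summation and Weyl's inequality (Lemma~2.4 of \cite{V}) give $|S(\alpha)|\leq P^{n-\tau/5}$.

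Let $CP^{-m/8}\leq\lambda\leq P^{-\tau/5}$. By Lemma~\ref{level} with $L=(C/\lambda)^{4/m}$, the $\alpha$ with $\lambda<P^{-n}|S(\alpha)|\leq2\lambda$ contribute
$$
\ll P^{n-3R}\lambda^{1-12R/m}\leq P^{n-3R}\lambda^{1/4}.
$$
The sum over dyadic $\lambda$ is $O(P^{n-3R-\tau/20})$. The remaining points of $\mathcal E\setminus\mathfrak M(P^\varpi)$ contribute $O(P^{n-m/8-R})$, which is $O(P^{n-3R-1/8})$ because $m\geq16R+1$.
\end{proof}

\section{The error term}

Let $\mathcal E_0$ be the set of $\alpha\in\T$ such that $M(\alpha)>M(\alpha+a/p)$ for every $a\not\equiv0\bmod p$, and put
$$
\mathcal E=\mathcal E_0\cup(\mathfrak M+q_1^{-1}\Z^R).
$$
This set is invariant under $q_1^{-1}\Z^R$. A coset of $p^{-1}\Z^R$ clearly contains at most one point of $\mathcal E_0$. It also contains at most one point of $\mathfrak M+q_1^{-1}\Z^R$. Otherwise some $a/p+c/q_1$ with $a\not\equiv0\bmod p$ would be within $2P^{\varpi_0-3}$ of a rational vector with denominator at most $P^{2\varpi_0}<p$, whereas the distance between two such vectors is at least $(pq_1P^{2\varpi_0})^{-1}$. So $\mathcal E$ meets each coset in at most two points, and has measure at most $2p^{-R}$.

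\begin{proposition}\label{error}
We have
$$
\int_{\T\setminus\mathcal E}S(\alpha)\,\mathrm d\alpha\ll P^{n-3R-(7R-11)/120}.
$$
\end{proposition}

We shall expand the square of the norm in Lemma~\ref{lower}. The next lemma will control the terms in which the two values of $a$ coincide.

\begin{lemma}\label{diag}
Uniformly in $\alpha$,
$$
\sum_{\substack{a,a'\bmod p\\ a\neq a'}}M(\alpha+a/p)M(\alpha+a'/p)\ll p^R\Theta^2.
$$
\end{lemma}

\begin{proof}
Put $T_z(\beta)=P^{-n}\sum_xW_z(x/P)e(\beta\cdot\Delta_zf(x))$, and for $\xi\in(\R/\Z)^n$ let
\begin{align*}
\Phi_\beta(\xi)&=\sum_{y\in\Z^n}T_{q_1y}(\beta)e(\xi\cdot y)\\
&=P^{-n}\sum_{u\bmod q_1}\Bigl|\sum_{y\in\Z^n}w\Bigl(\frac{u+q_1y}P\Bigr)e(\beta\cdot f(u+q_1y)+\xi\cdot y)\Bigr|^2.
\end{align*}
Then $M(\beta)=(q_1/P)^n\Phi_\beta(0)$. The product $\Phi_\beta\Phi_{\beta'}$ is a non-negative trigonometric polynomial with $O(Z^n)$ frequencies. Each of its coefficients is bounded by its integral, so its value at $0$ is at most $O(Z^n)$ times the integral. By Parseval's identity,
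$$
M(\beta)M(\beta')\ll\E_z^{q_1}\,T_z(\beta)\overline{T_z(\beta')},
$$
where the right side is real and non-negative. We may therefore sum over $\beta=\alpha+a/p$ and $\beta'=\alpha+a'/p$ without inserting absolute values. The sum in the lemma is thus
$$
\ll\E_z^{q_1}\E_h^1\,P^{-n}\sum_xW_z\Bigl(\frac{x+h}P\Bigr)W_z\Bigl(\frac xP\Bigr)\kappa_{z,h}(x)\,e(\alpha\cdot\Delta_h\Delta_zf(x)),
$$
where
$$
\kappa_{z,h}=\sum_{a\neq a'}e_p\bigl(a\cdot\Delta_zf(\cdot+h)-a'\cdot\Delta_zf\bigr)=\nu_p(\Delta_zf,\Delta_h\Delta_zf)-\nu_p(\Delta_h\Delta_zf).
$$
The polynomials $\Delta_h\Delta_zf$ have degree at most one. By Lemma~\ref{poisson}(i), \eqref{star} and Lemma~\ref{char}, the normalised sum over $x$ is $O(B(s_2(z,h)+2R))$. Now apply \eqref{avg}.
\end{proof}

For the other terms, fix $\alpha$ and write $v(a,b)=v(\alpha+a/p+b/q_2)$.

\begin{lemma}\label{off}
The following bounds hold uniformly in $\alpha$ and in the unsummed variables:
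\begin{align}
\langle v(a,b),v(a',b')\rangle&\ll p^{R/4}\Theta\qquad(a\neq a'),\label{off1}\\
\sum_{a:\,a\neq a'}\sum_b\langle v(a,b),v(a',b')\rangle&\ll(pq_2)^{R/2}\Theta,\label{off2}\\
\sum_{a,a':\,a\neq a'}\sum_{b,b'}\langle v(a,b),v(a',b')\rangle&\ll(pq_2)^R\Theta.\label{off3}
\end{align}
\end{lemma}

\begin{proof}
By \eqref{inner}, each left side has the form
\begin{equation}\label{shape}
\E_z^{q_1}\,P^{-n}\sum_xW_z(x/P)g_z(x)K_z(x)e(\alpha\cdot\Delta_zf(x)),
\end{equation}
with $g_z$ periodic modulo $q_2$ and $K_z$ periodic modulo $p$. Put $\kappa_{z,h}=K_z(\cdot+h)\overline{K_z}$. By Lemma~\ref{poisson}(ii), \eqref{star} and Cauchy's inequality, any set $\mathcal Z$ of values of $z$ contributes
\begin{equation}\label{cs}
\ll\max_{z\in\mathcal Z}\|g_z\|_2\Bigl(\E_z^{q_1}\E_h^{q_2}\,\mathbf 1_{z\in\mathcal Z}\max_k|\hat\kappa_{z,h}(k)|\Bigr)^{1/2}.
\end{equation}

In \eqref{off1} we have $|g_z|=1$ and $K_z=e_p(a\cdot f(\cdot+z)-a'\cdot f)$. So $\kappa_{z,h}$ is a quadratic phase, whose Hessian is that of $(a-a')\cdot F$ at $h$. Its Fourier coefficients have modulus at most $p^{(c_{a-a'}(h)-n)/2}$. By Lemma~\ref{strata} with $H=Z\gg p^{1/2}$, the average of this is $O(p^{-m/2})$. As $p^{-m/4}\ll p^{R/4}\Theta$, we obtain \eqref{off1}.

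In \eqref{off2} we may translate $\alpha$ so that $a'=0$ and $b'=0$. Then $g_z=\nu_{q_2}(f(\cdot+z))$, which has norm $O(q_2^{R/2})$ by \eqref{nu}, and $K_z=\nu_p(f(\cdot+z))-1$. The function $\kappa_{z,h}$ is a translate of
$$
\bigl(\nu_p(f,\Delta_hf)-1\bigr)-\bigl(\nu_p(f(\cdot+h))-1\bigr)-\bigl(\nu_p(f)-1\bigr).
$$
By Lemma~\ref{char} and \eqref{sub}, its Fourier coefficients are $O(B(s_1(h)+2R))$. So \eqref{off2} follows from \eqref{avg} and \eqref{cs}.

In \eqref{off3} we have
$$
g_z=\nu_{q_2}(f,\Delta_zf),\qquad K_z=\nu_p(f,\Delta_zf)-\nu_p(\Delta_zf).
$$
Let $\mathcal Z$ be the set of $z$ for which $s_1(z)\leq n-2R$ both modulo $p$ and modulo $q_2$. By Lemma~\ref{strata} with $H=q_2$, the other $z$ have mass
$$
\ll q_2^{2R-n_0}\asymp P^{2R-(n_0+1)/2}.
$$
For these we use $|g_zK_z|\leq(pq_2)^{2R}\ll(pq_2)^RP^{3R/2}$. Their contribution to \eqref{shape} is $O((pq_2)^R\Theta)$, since $n_0\geq14R$.

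For $z\in\mathcal Z$ it follows from \eqref{dim} that $\|g_z\|_2\ll q_2^R$ and $\|K_z\|_2\ll p^R$. In particular $\hat\kappa_{z,h}\ll p^{2R}$. Moreover
$$
\kappa_{z,h}=\nu_p(\Delta_zf,\Delta_h\Delta_zf)\bigl(\nu_p(f,\Delta_hf)-\nu_p(f(\cdot+h))-\nu_p(f)+1\bigr).
$$
This is a signed sum of four functions $\nu_p(G)$. In each of them $G^\flat=\Delta_h\Delta_zf$, and the leading forms are a sublist of $(F,\partial_zF,\partial_hF,\partial_h\partial_zF)$. The signs add up to zero, so we may subtract $\nu_p(G^\flat)$ from each of the four. Lemma~\ref{char} and \eqref{sub} give $\hat\kappa_{z,h}\ll B(s_3+4R)$, where $s_3=s_3(z,h)$. Combining the two bounds, we have
$$
\hat\kappa_{z,h}(k)\ll p^{2R}\Bigl(p^{(s_3+1-n)/2}+\min\bigl(1,p^{s_3+2R-n}\bigr)\Bigr).
$$
We average this by Lemma~\ref{strata} with $H=Z$. Since $p^{1/2}\ll Z\ll p$, the worst case is $s_3=\sigma$ for the first term and $s_3=n-2R$ for the second. By \eqref{sizes} the average is
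$$
\ll p^{2R}\bigl(p^{(1-n_0)/2}+Z^{2R-n_0}\bigr)\ll p^{2R}\Theta^2.
$$
Inserting this in \eqref{cs} proves \eqref{off3}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{error}]
Fix $\alpha$. Call $(a,b)$ bad if $\alpha+a/p+b/q_2\in\mathcal E$, and good otherwise. There are at most $2q_2^R$ bad pairs. We have
$$
\Bigl\|\sum_{(a,b)\text{ good}}v(a,b)\Bigr\|_2^2=\Sigma_1+\Sigma_2,
$$
where $\Sigma_1$ and $\Sigma_2$ are the sums of $\langle v(a,b),v(a',b')\rangle$ over good pairs with $a=a'$ and with $a\neq a'$ respectively.

Write $M(a,b)=\|v(a,b)\|_2^2$. If $(a,b)$ is good, the definition of $\mathcal E_0$ provides an $a'\neq a$ with $M(a,b)\leq M(a',b)$. So for each $b$, Lemma~\ref{diag} yields
$$
\Bigl(\sum_{a:\,(a,b)\text{ good}}M(a,b)\Bigr)^2\leq2\sum_{a\neq a'}M(a,b)M(a',b)\ll p^R\Theta^2.
$$
Using Cauchy's inequality in $b$, we deduce that
$$
\Sigma_1\leq q_2^R\sum_{(a,b)\text{ good}}M(a,b)\ll q_2^{2R}p^{R/2}\Theta.
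$$

To estimate $\Sigma_2$ we start from the complete sum \eqref{off3}. We subtract the terms with $(a',b')$ bad and those with $(a,b)$ bad, using \eqref{off2} and its conjugate. Then we restore the terms in which both are bad, using \eqref{off1}. This gives
$$
\Sigma_2\ll\bigl((pq_2)^R+q_2^R(pq_2)^{R/2}+q_2^{2R}p^{R/4}\bigr)\Theta.
$$
Since $q_2\ll p^{1/2}$, both $\Sigma_1$ and $\Sigma_2$ are $O((pq_2)^R\Theta)$. By Lemma~\ref{lower} the integral is
$$
\ll P^n(pq_1q_2)^{-R/2}\Theta^{1/2}\asymp P^{n-3R+(3/2+\eta)R-(n_0-1)/8}.
$$
Finally,
$$
\frac{n_0-1}8-\Bigl(\frac32+\eta\Bigr)R\geq\frac{17R-1}8-\frac{3R}2-\frac{17R-1}{30}=\frac{7R-11}{120}.\qedhere
$$
\end{proof}

\section{The main term}

As $R\geq2$, the saving in Proposition~\ref{error} is positive. The set $\mathcal E$ contains $\mathfrak M$, and Proposition~\ref{small} applies to $\mathcal E\setminus\mathfrak M$. To finish the proof of Theorem~\ref{thm1} we need only the following.

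\begin{proposition}\label{main}
The series $\mathfrak S$ and the integral $\mathfrak J(w)$ converge absolutely, and for some $\delta>0$ we have
$$
\int_{\mathfrak M}S(\alpha)\,\mathrm d\alpha=\mathfrak S\,\mathfrak J(w)\,P^{n-3R}+O(P^{n-3R-\delta}).
$$
\end{proposition}

\begin{proof}
Let $Q=P^{\varpi_0}$. The arcs which make up $\mathfrak M$ are disjoint and have total measure $O(Q^{2R+1}P^{-3R})$. On each arc we sort $x$ into classes modulo $r$, replace $\theta\cdot f$ by $\theta\cdot F$, and compare the sum over each class with an integral. This gives
\begin{equation}\label{approx}
S(a/r+\theta)=P^nS_r(a)I(P^3\theta)+O(Q^2P^{n-1}).
\end{equation}
The error term integrates to $O(P^{n-3R-1/2})$.

As in \cite{RM1}, we now use \eqref{approx} in reverse to bound the tails. Put
$$
A(Q)=\sum_{r\leq Q}\sum_{(a,r)=1}|S_r(a)|\int_{|\gamma|\leq Q}|I(\gamma)|\,\mathrm d\gamma.
$$
For any large $Q$, take $P=Q^{1/\varpi_0}$. By \eqref{approx}, and Proposition~\ref{small} with $\varpi=\varpi_0/2$, there is a $\delta'>0$ such that
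$$
A(Q)-A(Q^{1/2})=P^{3R-n}\int_{\mathfrak M(Q)\setminus\mathfrak M(Q^{1/2})}|S(\alpha)|\,\mathrm d\alpha+O(P^{-1/2})\ll Q^{-\delta'}.
$$
Adding these bounds for $Q^2,Q^4,Q^8,\dots$, we see that $A(\infty)$ is finite and that $A(\infty)-A(Q)\ll Q^{-\delta'}$. The term $r=1$ shows that $\mathfrak J(w)$ converges absolutely. Taking any $w$ with $I(0)\neq0$ shows the same for $\mathfrak S$. It remains to integrate \eqref{approx} over $\mathfrak M$ and to complete the sum and the integral, at a cost of $O(P^{n-3R}Q^{-\delta'})$.
\end{proof}

We recall the usual positivity criteria (compare \cite{B}). Being absolutely convergent, $\mathfrak S$ is the product of the local densities
$$
\lim_{k\to\infty}\ell^{-k(n-R)}\#\{x\bmod\ell^k:f(x)\equiv0\bmod\ell^k\}.
$$
By Hensel's lemma it is positive if $f$ has a non-singular zero in $\Z_\ell^n$ for every prime $\ell$. Fourier inversion for the Fej\'er kernel and dominated convergence give
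\begin{equation}\label{real}
\mathfrak J(w)=\lim_{\varepsilon\to0^+}\varepsilon^{-R}\int_{\R^n}w(y)\prod_{i=1}^R\max\Bigl(0,1-\frac{|F_i(y)|}\varepsilon\Bigr)\,\mathrm dy.
\end{equation}
By the implicit function theorem, $\mathfrak J(w)>0$ if $w\geq0$ and $w$ is positive at a non-singular real zero of $F$.

\section{Weak approximation and sharp cuts}\label{last}

We turn to Theorem~\ref{thm2}, where $\sigma=0$. We may assume that $V$ has points over every completion of $\mathbb Q$. Suppose we are given a real zero $x_\infty\neq0$ of $F$, and primitive zeros $x_\ell\in\Z_\ell^n$ for finitely many primes $\ell$. Let $D$ be a product of large powers of these primes, and choose $x_0\in\Z^n$ with $x_0-x_\ell\in D\Z_\ell^n$ for each of them.

The system $f(x)=F(x_0+Dx)$ has cubic part $D^3F$, and it has a non-singular zero over $\Z_\ell$ for every prime $\ell$. Take $w\geq0$ with $w(x_\infty)>0$, supported in a small neighbourhood of $x_\infty$. Then $\mathfrak S\,\mathfrak J(w)>0$, so for large $P$ Theorem~\ref{thm1} produces a zero $x\in\Z^n$ of $f$ with $x/P$ close to $x_\infty$. The point $[x_0+Dx]\in V(\mathbb Q)$ approximates all the given local points. This proves the Hasse principle and weak approximation.

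Finally take $f=F$. By \eqref{real}, $\mathfrak J(w)=\int w\,\mathrm d\mu$ for a positive Radon measure $\mu$, which satisfies $\mu(t\mathcal A)=t^{n-3R}\mu(\mathcal A)$ for $t>0$. This scaling law shows that the cube $[-1,1]^n$ has positive measure and that its boundary has measure zero. Applying Theorem~\ref{thm1} to smooth majorants and minorants of the indicator function of the cube, we obtain the asserted asymptotic formula with $c=\mathfrak S\,\mu([-1,1]^n)>0$. \qed

\end{document}
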